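\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[paper=a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pd}{\check{\mathbb{P}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Finiteness of rational caustics for algebraic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

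\begin{abstract}
We study families of periodic trajectories for the billiard in a plane algebraic curve. We prove that a convex table with smooth algebraic boundary has only finitely many rational caustics, unless it is an ellipse, and that their number is bounded in terms of the degree. For these tables, this gives a form of Birkhoff's conjecture that requires only finitely many caustics, located anywhere in the phase space. Related results are obtained for algebraic caustics, for complex billiards, and for the heights of periodic trajectories.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $\Omega\subset\R^2$ be a compact, strictly convex domain with smooth boundary. The oriented lines that meet its interior form an open cylinder $\A$, and reflection in $\partial\Omega$ defines an area preserving twist map
\begin{equation}
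T\colon \A\to\A .
\end{equation}
A {\bf rational caustic} is a non-contractible, $T$-invariant, simple closed curve in $\A$ all of whose points are periodic. (We do not ask the envelope of these lines to be convex.) By Poncelet's theorem, an ellipse has such a curve for each rational rotation number in $(0,1/2)$.

The conjecture of Birkhoff, published by Poritsky \cite{Poritsky}, predicts that only ellipses are integrable. Here are three notions of integrability, each of which implies the next one:
\begin{enumerate}
\item[(a)] a neighborhood of the boundary of $\A$ is foliated by invariant circles;
\item[(b)] some annulus in $\A$ is foliated by non-contractible invariant circles;
\item[(c)] there are infinitely many rational caustics.
\end{enumerate}
Bialy proved that $\Omega$ is a disk if the whole cylinder is foliated \cite{Bialy}. Bialy and Mironov treated centrally symmetric tables that are foliated up to rotation number $1/4$ \cite{BM:symmetric}. Two recent preprints \cite{OpenAI1,OpenAI2} establish the conjecture in the form~(a), for smooth tables of positive curvature. For the weaker notions, the published results we know are perturbative. Near an ellipse, rigidity follows from the existence of a rational caustic of rotation number $1/q$ for every $q\geq3$ \cite{ADK,KS}. Huang \cite{Huang} studies tables near a non-circular ellipse which have one for every rational number in an interval.

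We consider (b) and (c) for algebraic tables, with no assumption of symmetry or of proximity to an ellipse. We say that $\Omega$ is an {\bf algebraic table} if $\partial\Omega$ is a regular real analytic curve which is contained in an algebraic curve. The Zariski closure $C\subset\P^2_\C$ of $\partial\Omega$ is then irreducible, and its degree $d$ is the {\bf degree} of the table. The curve $C$ may have arbitrary singularities, and any position with respect to the line at infinity. Ellipses are the tables of degree $2$.

\subsection{Main results}
Our main theorem shows that Property~(c) characterizes ellipses among algebraic tables, and does so uniformly.

\begin{mthm}\label{mthm:main}
For every $d\geq3$ there is an integer $N(d)$ such that, for every algebraic table of degree $d$,
\begin{enumerate}[\em (1)]
\item there are at most $N(d)$ rational caustics;
\item there are at most $N(d)$ integers $q$ for which $T$ has infinitely many points of minimal period $q$.
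\end{enumerate}
\end{mthm}

Exceptions do occur. The curve with support function $9+\cos3\theta$ is algebraic and has constant width (see \cite{Rabinowitz}), so its normals form a rational caustic of period $2$. Assertion~(2) concerns all families of periodic trajectories, including those inside elliptic islands. This gives the following version of Birkhoff's conjecture.

\begin{cor}\label{cor:birkhoff}
Let $\Omega$ be an algebraic table. Assume that an annulus in $\A$, contractible or not, is continuously foliated by circles which are invariant under a fixed iterate of $T$, and that their rotation number is not constant. Then $\Omega$ is an ellipse. In particular, an algebraic table that satisfies {\em (b)} is an ellipse.
\end{cor}

Mather proved that his $\beta$-function is differentiable at a rational number only if there is a rational caustic with this rotation number \cite{Mather}. Thus, \emph{the $\beta$-function of an algebraic table of degree $d\geq3$ has a corner at every rational point of $(0,1)$, with at most $N(d)$ exceptions}.

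Our second result allows irrational rotation numbers. Denote by $e$ the unit vector of an oriented line and by $x$ any point on it. The form $\lambda=\langle x,de\rangle$ is well defined on $\A$, and $d\lambda$ is the invariant area form. The {\bf action} of a closed curve in $\A$ is the integral of $\lambda$ along it. Up to sign, the action of a contractible simple curve is the area it encloses, and the action of the family of tangents to an oval is the perimeter of the oval.

\begin{mthm}\label{mthm:algebraic}
Let $\Omega$ be an algebraic table of degree $d\geq3$. Consider the simple closed curves in $\A$ which are regular real analytic, semi-algebraic, invariant under some iterate of $T$, and of non-zero action. They form at most $N(d)$ orbits under $T$. In particular, at most $N(d)$ caustics of $\Omega$ are analytic algebraic ovals of positive curvature.
\end{mthm}

This should be compared with the polynomial version of Birkhoff's conjecture, which was formulated by Bolotin and proved by Bialy, Mironov and Glutsyuk \cite{Bolotin,BM:angular,Glutsyuk:JEMS}. Glutsyuk deduced from it that only conics have a complex caustic \cite{Glutsyuk:caustics}. In that notion, \emph{all} the complex tangents to the caustic through a point of $\partial\Omega$ are permuted by the reflection. A real caustic constrains only two of these tangents, and Glutsyuk points out that this is the obstacle to applying his theorem to integrable algebraic tables. Theorems~\ref{mthm:main} and~\ref{mthm:algebraic} make no assumption on the other tangents.

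\subsection{Complex billiards and proof strategy}
The law of reflection makes sense for a complex plane curve $C$ (see \cite{Glutsyuk:quadrilateral} and \S\ref{par:reflection}). A line meets $C$ in $d$ points, so a trajectory can be continued in $d-1$ ways at each step. We call $C$ {\bf admissible} if it is irreducible, has degree at least $3$, and is not one of the explicit curves, called spirals, which are defined in \S\ref{par:spirals}. Every algebraic table other than an ellipse gives an admissible curve (Lemma~\ref{lem:table}).

\begin{mthm}\label{mthm:complex}
Let $C$ be an admissible curve of degree $d$. There is an algebraic curve $Z$ in the dual plane, of degree bounded in terms of $d$, with the following property: for every $n$, only finitely many $n$-periodic complex trajectories have no side in $Z$.
\end{mthm}

The point is that $Z$ does not depend on $n$. The analogous statement for an automorphism of a projective surface with positive entropy is that it has finitely many periodic curves (see \cite{Kawaguchi:AJM}, and \cite[\S3]{CD} for a bound on their degrees).

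Theorem~\ref{mthm:complex} follows from a convexity inequality. We find an integer $k$ such that
\begin{equation}\label{eq:intro}
\deg\ell_0+\deg\ell_{2k}\geq3\deg\ell_k
\end{equation}
for every algebraic one-parameter family of trajectories whose successive sides $\ell_i$ do not stay in $Z$. No periodic sequence of positive degrees can satisfy this inequality at all times. To prove \eqref{eq:intro}, we consider the operator that averages the $d$ reflections of a line, acting on divisor classes over the dual plane. If degrees grow slowly, this operator fixes a nef class. We attach to such a class a weighted set of foci, of total mass at most~$1$, and deduce that $C$ is a conic or a spiral. If degrees grow fast, Siu's inequality gives \eqref{eq:intro}. Since the real billiard follows only one branch among exponentially many, we must also pass from averages to individual branches. For this we prove that the varieties of trajectories are irreducible.

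Several ingredients come from earlier work. Cantat and Dujardin \cite[\S5.2]{CD} construct nef eigenclasses of averaged pull-back operators for groups of automorphisms, building on Kawaguchi \cite{Kawaguchi:Crelle}. We do this in the space of classes on all birational models, where eigenclasses of rational maps were obtained by Boucksom, Favre and Jonsson \cite{BFJ}. The use of Siu's inequality to get recursive inequalities between degrees is taken from Xie \cite{Xie}. The degree growth of complex billiards was first studied by Weinreich, who gave an upper bound for smooth curves and a lower bound for generic ones \cite{Weinreich1,Weinreich2}. Our proofs use neither the polynomial Birkhoff theorem nor \cite{OpenAI1,OpenAI2}.

\subsection{Heights}
The arithmetic counterpart of \eqref{eq:intro} has the following consequence.

\begin{cor}\label{cor:height}
Let $C$ be an admissible curve defined over $\overline\Q$. There is a curve $Z$ in the dual plane such that the sides of the periodic trajectories with no side in $Z$ are algebraic points of bounded height.
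\end{cor}

By Northcott's theorem, only finitely many of these sides are defined over number fields of a given degree.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces complex billiards and divisor classes. In Section~\ref{sec:classes} we determine which curves may carry an invariant class. Inequality~\eqref{eq:intro}, Theorem~\ref{mthm:complex} and Corollary~\ref{cor:height} are proved in Section~\ref{sec:degrees}. In Section~\ref{sec:real} we return to convex tables, prove Theorems~\ref{mthm:main} and~\ref{mthm:algebraic}, and list some questions that remain open.

\section{Complex billiards and divisor classes}\label{sec:prelim}

\subsection{Reflection and trajectories}\label{par:reflection}
We use the isotropic coordinates $(z,w)$ of $\C^2$, in which the Euclidean plane is $\{w=\overline z\}$. The line $az+bw+c=0$ is the point $[a:b:c]$ of the dual plane $\Pd$, and its slope is $u=-b/a$. The isotropic lines form two pencils $I=\{b=0\}$ and $I'=\{a=0\}$. They meet at the line at infinity $\ell_\infty=[0:0:1]$.

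Let $C$ be an irreducible plane curve of degree $d\geq2$, with normalization $\widehat C$. The functions $z$, $w$ and $t=dz/dw$ are meromorphic and non-constant on $\widehat C$. The incidence surface
\[
Y=\{(x,\ell)\in\widehat C\times\Pd\;;\;x\in\ell\}
\]
is a $\P^1$-bundle over $\widehat C$, with function field $\C(C)(u)$. The second projection
\begin{equation}\label{eq:pi}
\pi\colon Y\to\Pd,\qquad \pi(x,u)=[1:-u:uw-z],
\end{equation}
is a finite morphism of degree $d$. We denote its branch curve by $\Delta$; it contains the dual curve of $C$. An irreducible curve in a birational model of $Y$ is {\bf horizontal} if it dominates $\widehat C$.

A real line of angle $\theta$ has slope $\exp(2i\theta)$. So the reflection is the birational involution of $Y$ given by
\begin{equation}
\sigma(x,u)=(x,\,t(x)^2/u).
\end{equation}
It is regular above the set $C^\circ$ of smooth points of $C\cap\C^2$ at which $t\neq0,\infty$. Above $C^\circ$, the map $\pi$ is \'etale except along the {\bf tangent section} $\{u=t\}$, which $\sigma$ fixes pointwise.

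For $n\geq1$, a {\bf trajectory} of length $n$ is a sequence $(\ell_0,x_1,\ell_1,\dots,x_n,\ell_n)$ such that
\begin{itemize}
\item $x_i\in C^\circ$, and $\ell_{i-1}$ meets $C$ transversally at $x_i$;
\item $\sigma(x_i,\ell_{i-1})=(x_i,\ell_i)$;
\item $x_{i+1}\neq x_i$.
\end{itemize}
The lines $\ell_i$ are its {\bf sides}. Periodic trajectories are defined in the same way, with indices in $\Z/n\Z$. The trajectories of length $n$ form an open subset $X_n$ of an iterated fiber product of \'etale maps. Hence $X_n$ is a smooth surface, a priori disconnected, and each map $\ell_i\colon X_n\to\Pd$ is \'etale, of generic degree $d(d-1)^{n-1}$.

\subsection{Spirals}\label{par:spirals}
We say that $C$ is a {\bf spiral} if there are rational numbers $\beta,\beta'\in[0,1]$, points $p,p'\in\C$ and a constant $\mu\neq0$ such that
\begin{equation}\label{eq:spiral}
\frac{dz}{(z-p)^{\beta}}=\mu\,\frac{dw}{(w-p')^{\beta'}}
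\end{equation}
along $C$. This means that suitable powers of the two sides are equal, so it is an algebraic condition. Circles, parabolas and the monomial curves $z^m=w^n$ are spirals.

\begin{lem}\label{lem:table}
The Zariski closure of the boundary of an algebraic table of degree $d\geq3$ is admissible.
\end{lem}

\begin{proof}
Assume that \eqref{eq:spiral} holds. Along $\partial\Omega$, outside a finite set, we get
\[
d\arg t=\beta\,d\arg(z-p)+\beta'\,d\arg(z-\overline{p'}).
\]
Since $t$ is the square of the unit tangent vector, the integral of the left hand side is $4\pi$. The integral of $d\arg(z-p)$ is $2\pi$, $\pi$ or $0$, according as $p$ lies inside, on, or outside $\partial\Omega$. Therefore $\beta=\beta'=1$, and both $p$ and $\overline{p'}$ lie inside. Integrating \eqref{eq:spiral} along $\partial\Omega$ gives $\mu=-1$. Thus $(z-p)(w-p')$ is constant, and $d=2$.
\end{proof}

\subsection{Weil and Cartier classes}\label{par:weil}
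We recall some facts from \cite[\S\S1--2]{BFJ}. Let $S$ be an irreducible surface, and let $X$ range over its smooth projective birational models. A {\bf Weil class} $\alpha$ on $S$ is a family of real numerical divisor classes $\alpha_X$, compatible with push-forward. It is {\bf nef} if every $\alpha_X$ is nef. It is {\bf Cartier} if it is obtained by pull-back from one model. Weil classes are endowed with the topology of convergence on each model; then $\alpha$ is the limit of the Cartier classes determined by the $\alpha_X$.
\begin{enumerate}[(W1)]
\item The intersection product extends to nef Weil classes. Two non-zero nef classes satisfy $\alpha\cdot\alpha'\geq\sqrt{\alpha^2\,\alpha'^2}$, with equality only if they are proportional.
\item Let $L$ be the class of a line in $\Pd$. Every non-zero nef class on $\Pd$ satisfies $\alpha\cdot L>0$, and those with $\alpha\cdot L=1$ form a compact set.
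\item A dominant rational map $\varphi$ between surfaces induces continuous operators $\varphi^*$ and $\varphi_*$ on Weil classes. They preserve Cartier classes and nef classes, they satisfy the projection formula, and $\varphi_*\varphi^*=\deg\varphi$.
\end{enumerate}
By definition, an {\bf invariant class} of $C$ is a nef Weil class $\alpha$ on $\Pd$ such that
\begin{equation}
\alpha\cdot L=1\quad\text{and}\quad\sigma^*\pi^*\alpha=\pi^*\alpha .
\end{equation}

\begin{eg}\label{eg:ellipse}
Let $C$ be a non-circular ellipse. The duals of its confocal conics form a pencil, whose base points are the four isotropic lines through the foci. If the $E_i$ are the corresponding exceptional divisors, then $L-\frac12(E_1+E_2+E_3+E_4)$ is an invariant class.
\end{eg}

\section{Invariant classes and foci}\label{sec:classes}

In this section we prove the following result.

\begin{thm}\label{thm:classification}
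An irreducible curve of degree $d\geq2$ that has an invariant class is a conic or a spiral.
\end{thm}

The model for the proof is Laguerre's theorem: the product of the slopes of the tangents from a point to an algebraic curve is determined by the foci of that curve. For a polynomial integral, this amounts to restricting the integral to isotropic lines, a classical device; see \cite[\S4.4.1]{Ivrii} for a recent argument of this kind. An invariant class need not come from an integral, and it may have infinitely many base points, so we work with valuations.

\subsection{A first integral on valuations}
Fix an invariant class $\alpha$. If $X\to\Pd$ is a sequence of blow-ups, write
\[
\alpha_X=L-D_X,\qquad D_X=\sum_o m_oE_o .
\]
Here $o$ runs over the points that are blown up, proper or infinitely near, and $E_o$ is the total transform of the exceptional curve of $o$. The number $m_o$ does not depend on $X$. Since $\alpha$ is nef, we have $m_o\geq m_{o'}\geq0$ whenever $o'$ is infinitely near to $o$.

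Let $v$ be a divisorial valuation of $\C(\Pd)$, or the order of vanishing along a non-constant formal arc in $\Pd$. We set
\[
g(v)=\sup_X\,v(D_X)\geq0 .
\]
When $v$ is divisorial, $v(D_X)=g(v)$ as soon as the center of $v$ in $X$ is a curve.

\begin{lem}\label{lem:limit}
Let $(v_j)$ be a sequence of divisorial valuations centered at a point of $\Pd$. Assume that, on the local ring of this point, $v_j$ increases to the order of vanishing along a non-constant arc $\gamma$. Then $g(v_j)$ converges to $g(\gamma)$.
\end{lem}

\begin{proof}
Fix $X$, and let $D$ be an exceptional $\Q$-divisor such that $-D$ is relatively ample. Then $\mathcal O_X(-mD)=\mathfrak a\,\mathcal O_X$ for some $m\geq1$ and some ideal sheaf $\mathfrak a$ on $\Pd$. Hence $v_j(D)=v_j(\mathfrak a)/m$ increases to $\gamma(D)$. Such divisors span the space of exceptional divisors, and $D_X$ is a limit of them because $-D_X$ is relatively nef. So $v_j(D_X)$ increases to $\gamma(D_X)$, and we can exchange the suprema over $j$ and $X$.
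\end{proof}

A divisorial valuation $v$ of $\C(Y)$ restricts to a divisorial valuation of $\C(\Pd)$, so we may define
\begin{equation}
\Lambda(v)=g(v)+\min\{0,\,v(u),\,v(uw-z)\}-\tfrac12\,v(u).
\end{equation}

\begin{lem}\label{lem:integral}
We have $\Lambda(\sigma_*v)=\Lambda(v)$ for every divisorial valuation $v$ of $\C(Y)$.
\end{lem}

\begin{proof}
Choose a smooth model $Y'\to Y$ on which $\sigma$ is an automorphism and the center of $v$ is a curve. Set $\mathbf D=-\sum\Lambda(\ord_D)\,D$, where $D$ runs over the prime divisors of $Y'$. By \eqref{eq:pi}, $\mathbf D$ is the trace on $Y'$ of the pull-back of $\frac12(I+I')-D_X$, for every sufficiently high model $X$. So its class is $(\pi^*\alpha)_{Y'}$, and $\mathbf D-\sigma^*\mathbf D$ is numerically trivial.

Since $\pi$ is finite, no horizontal curve is contracted by $Y'\to\Pd$. The horizontal part of $\mathbf D$ is therefore half the sum of the sections $\{u=0\}$ and $\{u=\infty\}$, which $\sigma$ exchanges. Thus $\mathbf D-\sigma^*\mathbf D$ is supported in fibers of $Y'\to\widehat C$. By Zariski's lemma it is a linear combination of full fibers, so $\sigma^*$ fixes it. But $\sigma^*$ also changes its sign. Hence it vanishes.
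\end{proof}

\subsection{Focal weights}
Identify $I$ with $\P^1$ by $p\mapsto[1:0:-p]$, so that $\infty$ corresponds to $\ell_\infty$. For $p\in\P^1$, let $\beta_p$ be the sum of the $m_o$, taken over $p$ and the points infinitely near to $p$ on the strict transforms of $I$. Define $\beta'_p$ in the same way, using $I'$ and $p\mapsto[0:1:-p]$. Intersecting $\alpha_X$ with the strict transforms of $I$ and $I'$, we get
\begin{equation}\label{eq:mass}
\sum_{p\in\P^1}\beta_p\leq1,\qquad\sum_{p\in\P^1}\beta'_p\leq1 .
\end{equation}
In Example~\ref{eg:ellipse}, each focus has weight $1/2$. Put $\kappa(p)=1-\beta_p$ for $p\in\C$ and $\kappa(\infty)=-\beta_\infty$, and define $\kappa'$ similarly. For $\xi\in\widehat C$, denote by $e_\xi$ and $e'_\xi$ the local degrees at $\xi$ of the maps $z,w\colon\widehat C\to\P^1$.

\begin{lem}\label{lem:weights}
For every $\xi\in\widehat C$,
\begin{equation}\label{eq:weights}
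e_\xi\,\kappa(z(\xi))=e'_\xi\,\kappa'(w(\xi)).
\end{equation}
Moreover, one of the following holds:
\begin{enumerate}[\em (i)]
\item $\beta_\infty>0$ and $\beta'_\infty>0$;
\item $\beta_\infty=\beta'_\infty=0$, and $e_\xi=e'_\xi$ at every common pole of $z$ and $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ord=\ord_\xi$, $e=e_\xi$, $e'=e'_\xi$ and $s=\ord t$. For $u_0\in\C(C)$ and $j\in\Z$, the formula
\[
v_{u_0,j}\Big(\sum_i f_i\,(u-u_0)^i\Big)=\min_i\,(\ord f_i+ij),\qquad f_i\in\C(C),
\]
defines a divisorial valuation of $\C(Y)$.

\smallskip
{\bf Step 1.}-- We have $\sigma_*v_{0,j}=v_{0,2s-j}$. For large $j$,
\begin{align*}
\Lambda(v_{0,j})&=g(v_{0,j})+\min\{0,\ord z\}-j/2,\\
\Lambda(v_{0,2s-j})&=g(v_{0,2s-j})+\min\{0,\ord w\}+s-j/2 .
\end{align*}
Also, for large $j$, the valuation $v_{0,j}$ is monomial at the point where the section $\{u=0\}$ meets the fiber of $\xi$. As $j\to\infty$, it increases to the order of vanishing at $\xi$ of the restriction to this section. The image by $\pi$ of this germ of section is the arc $[1:0:-z]$, which lies in $I$ and has local degree $e$. By Lemma~\ref{lem:limit}, $g(v_{0,j})$ converges to $e\beta_{z(\xi)}$. Likewise $g(v_{0,2s-j})$ converges to $e'\beta'_{w(\xi)}$. Since $s=\ord dz-\ord dw$, Lemma~\ref{lem:integral} yields
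\[
\ord dz-\min\{0,\ord z\}-e\beta_{z(\xi)}=\ord dw-\min\{0,\ord w\}-e'\beta'_{w(\xi)} .
\]
The order of $dz$ is $e-1$ if $z(\xi)$ is finite, and $-e-1$ otherwise. In both cases the left hand side equals $e\kappa(z(\xi))-1$. This proves \eqref{eq:weights}.

\smallskip
{\bf Step 2.}-- If $m_{\ell_\infty}>0$, then (i) holds. Assume that $m_{\ell_\infty}=0$. Then $\beta_\infty=\beta'_\infty=0$, and $g$ vanishes on all valuations centered at $\ell_\infty$. Suppose that $\xi$ is a common pole of $z$ and $w$ with $e\neq e'$. Then $s=e'-e\geq1-e$, and the function $tw/z$ takes the value $e/e'$ at $\xi$.

Take $v=v_{z/w,\,s+1}$. We have $v(u)=s$ and $v(uw-z)=1-e$, so that
\[
\Lambda(v)\geq1-e-s/2 .
\]
The valuation $v'=\sigma_*v$ satisfies $v'(u)=s$. The residue of $t^2w/(uz)$ with respect to $v$ is $(e/e')^2\neq1$, hence $v'(uw-z)=v(t^2w/u-z)=-e$. As $-e<\min\{0,s\}$, the center of $v'$ in $\Pd$ is $\ell_\infty$. Thus $\Lambda(v')=-e-s/2$, which contradicts Lemma~\ref{lem:integral}.
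\end{proof}

\subsection{From weights to differential forms}
From now on we forget $\alpha$, and keep only \eqref{eq:mass} and the conclusions of Lemma~\ref{lem:weights}. We write $|\beta|=\sum_{p\in\C}\beta_p$.

\begin{pro}\label{pro:form}
There are finitely supported families of non-negative rational numbers $(\beta_p)_{p\in\C}$ and $(\beta'_p)_{p\in\C}$, and a constant $\mu\neq0$, such that
\begin{equation}\label{eq:form}
\omega:=\frac{dz}{\prod_p(z-p)^{\beta_p}}=\mu\,\frac{dw}{\prod_p(w-p)^{\beta'_p}}
\end{equation}
along $C$, and such that one of the following holds:
\begin{enumerate}[\em (1)]
\item $|\beta|<1$, $|\beta'|<1$, and $z$ and $w$ have the same set of poles;
\item $|\beta|=|\beta'|=1$, and $z$ and $w$ have the same order at each common pole.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\Xi\subset\widehat C$ be the finite set where $z$ or $w$ is ramified or infinite. Outside $\Xi$, Equation~\eqref{eq:weights} reads $\beta_{z(\xi)}=\beta'_{w(\xi)}$. Choose $\varepsilon>0$ smaller than all non-zero weights $\beta_{z(\xi)}$, $\beta'_{w(\xi)}$ with $\xi\in\Xi$, and replace by $0$ every weight smaller than $\varepsilon$. This preserves \eqref{eq:mass}, \eqref{eq:weights}, $\beta_\infty$ and $\beta'_\infty$, and makes the supports finite. Once the supports are fixed, all our conditions are linear equalities and inequalities with rational coefficients. So we may assume that the weights are rational.

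Let $n$ and $n'$ be the degrees of $z$ and $w$. The sum over $\xi$ of $e_\xi\kappa(z(\xi))-1$ is $\deg(dz)+n(1-|\beta|-\beta_\infty)$. Hence
\begin{equation}\label{eq:sum}
n\,(1-|\beta|-\beta_\infty)=n'\,(1-|\beta'|-\beta'_\infty).
\end{equation}
The order at $\xi$ of $dz/\prod(z-p)^{\beta_p}$ is $e_\xi\kappa(z(\xi))-1$ if $z(\xi)$ is finite, and $e_\xi(|\beta|-1)-1$ otherwise. Thus, to prove \eqref{eq:form}, it suffices to check that \eqref{eq:weights} remains true when $\kappa(\infty)$ and $\kappa'(\infty)$ are replaced by $|\beta|-1$ and $|\beta'|-1$.

In case (i), we have $|\beta|,|\beta'|<1$, and $\kappa$, $\kappa'$ are positive on $\C$ and negative at $\infty$. So $z$ and $w$ have the same poles, and the ratio $e_\xi/e'_\xi$ equals $\beta'_\infty/\beta_\infty$ at each of them. This ratio is then $n/n'$. By \eqref{eq:sum} we get $n(1-|\beta|)=n'(1-|\beta'|)$, as required, and (1) holds.

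In case (ii), Equation~\eqref{eq:sum} shows that $|\beta|=1$ if and only if $|\beta'|=1$. If so, there is nothing to check and (2) holds. If not, $\kappa$ and $\kappa'$ vanish only at $\infty$, so $z$ and $w$ have the same poles, with the same orders. Then $n=n'$ and $|\beta|=|\beta'|$, and (1) holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classification}}
Let $r$ and $r'$ be the least common denominators of the $\beta_p$ and of the $\beta'_p$. We regard $\omega$ as a $1$-form over an algebraic closure of $\C(C)$. Let $S$ and $S'$ be the compact Riemann surfaces with function fields $\C(z,\omega/dz)$ and $\C(w,\omega/dw)$. They are cyclic covers of the $z$-line and of the $w$-line, of degrees $r$ and $r'$. The form $\omega$ is defined on both, and each Galois group acts on it by a faithful character. Let $\widehat S$ be the common cover given by the compositum of the two fields.

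\begin{lem}\label{lem:core}
Assume that $z$ and $w$ have the same set of poles, and that $\C(z)\cap\C(w)\neq\C$. Then either $C$ is a spiral, or $|\beta|=1$ and $r\leq2$.
\end{lem}

\begin{proof}
By L\"uroth's theorem, $\C(z)\cap\C(w)=\C(y)$ for some $y$. Let $M$ be a finite Galois extension of $\C(y)$ containing $\C(C)$. Its Galois group is generated by $\Gal(M/\C(z))$ and $\Gal(M/\C(w))$. The common polar set of $z$ and $w$ is an orbit of each of these subgroups, so it is a fiber of $y$. We may assume that it is the fiber above $\infty$. Then $y=f(z)=h(w)$ for two polynomials $f$ and $h$.

The function $(\omega/dy)^{rr'}$ lies in $\C(z)\cap\C(w)$. Hence, up to a constant factor, $\omega=dy/\prod_c(y-c)^{\gamma_c}$ with $\gamma_c\in\Q$. Comparing orders, we find
\[
1-\beta_p=\deg_p(f)\,(1-\gamma_{f(p)}),\qquad 1-|\beta|=\deg(f)\Big(1-\sum_c\gamma_c\Big),
\]
where $\deg_p$ is the local degree; the same relations hold for $\beta'$ and $h$. Thus $\gamma_c\geq0$, $\sum\gamma_c\leq1$, and $\gamma_c\geq1/2$ if $c\in\C$ is a critical value of $f$ or of $h$.

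If there are two such values, then $\gamma_c=1/2$ at both and $\gamma_c=0$ elsewhere, so $|\beta|=1$ and $r\leq2$. Otherwise there is $c\in\C$ such that $f$ and $h$ are unramified above $\C\setminus\{c\}$. Then $y-c$ is a constant multiple of $(z-p)^m$ and of $(w-p')^{m'}$, for some $p,p'$ and $m,m'\geq 1$. Taking logarithmic derivatives shows that $C$ is a spiral.
\end{proof}

To apply this lemma we construct a second form that is defined on both $S$ and $S'$, in the spirit of the study of essential $1$-forms by Hrushovski and Itai \cite{HI}. If $\Sigma$ is a finite subset of a compact Riemann surface $R$, then
\[
H^1(R\setminus\Sigma;\C)=H^0(R,\Omega^1_R(\Sigma))\oplus\overline{H^0(R,\Omega^1_R)} .
\]
This decomposition is compatible with pull-backs and with enlarging $\Sigma$. Let $\eta_1$ and $\eta_2$ be the first components of the classes of $\omega$ and $\overline\omega$. They have at most simple poles. They can be computed on $S$, on $S'$ or on $\widehat S$, with the same result, and both Galois groups multiply them by roots of unity. Consequently:
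\begin{enumerate}
\item[($*$)] \emph{if some $\eta_i$ is not a constant multiple of $\omega$, then $(\eta_i/\omega)^{rr'}$ is a non-constant element of $\C(z)\cap\C(w)$.}
\end{enumerate}
We now go through the two cases of Proposition~\ref{pro:form}.

\subsubsection{Case (1)}
Here $\omega$ has poles of order at least $2$ above $\infty$. If $\eta_1$ or $\eta_2$ is non-zero, then $C$ is a spiral by ($*$) and Lemma~\ref{lem:core}.

Otherwise the class of $\omega$ is both holomorphic and anti-holomorphic, so it vanishes. Then $\omega=dH$ for a meromorphic function $H$ on $S$, which we can choose to transform by the same character as $\omega$. Since $\omega$ is holomorphic above $\C$, the function $H^r$ is a polynomial in $z$, and its degree is $r(1-|\beta|)$. If $\beta_p>0$, the points above $p$ have a non-trivial stabilizer in the Galois group, so $H$ vanishes there. Then $H^r$ vanishes at $p$ to order $r(1-\beta_p)$. It follows that
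\[
\sum_{\beta_p>0}(1-\beta_p)\leq1-|\beta| ,
\]
which means that at most one $\beta_p$ is non-zero. The same argument applies to $\beta'$, so $C$ is a spiral.

\subsubsection{Case (2)}
If $r=1$, then $\omega=dz/(z-p)$. If $r\geq2$, the poles of $\omega$ on $S$ are the $r$ points above $\infty$; they are simple, and the residues form a coset of the group of $r$-th roots of unity. Pulling back multiplies residues by positive integers. So the residues of $\omega$ on $\widehat S$ lie on a real line through the origin if and only if $r\leq2$, and likewise if and only if $r'\leq2$.

Assume that $r,r'\geq3$. Then $z$, $w$ and $\omega$ have the same poles. The residues of $\eta_2$ are the opposites of the complex conjugates of those of $\omega$, so $\eta_2$ is not a constant multiple of $\omega$. By ($*$) and Lemma~\ref{lem:core}, $C$ is a spiral.

Assume that $r,r'\leq2$. If $r=r'=1$, then $C$ is a spiral, so by symmetry we suppose that $r'=2$. We can write $\omega=d\zeta/\zeta$, where $z$ is an affine function of $\zeta$ if $r=1$, and of $\zeta+1/\zeta$ if $r=2$. Similarly $\omega=\mu\,d\zeta'/\zeta'$, where $w$ is an affine function of $\zeta'+1/\zeta'$. A pole of $z$ is a pole of $\omega$, hence of $w$. At such a point $z$ and $w$ have the same order, so $\ord\zeta=\pm\ord\zeta'\neq0$ and $\mu=\pm1$. Thus $\zeta'$ is a constant multiple of $\zeta^{\pm1}$. Both $z$ and $w$ are then linear combinations of $1$, $\zeta$ and $1/\zeta$, and $C$ is a conic. This proves Theorem~\ref{thm:classification}. \qed

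\section{Degrees in families of trajectories}\label{sec:degrees}

In this section $C$ is an admissible curve of degree $d$. By Theorem~\ref{thm:classification} it has no invariant class. We use this fact twice.

\subsection{Irreducibility}

\begin{pro}\label{pro:irreducible}
The surface $X_n$ is irreducible for every $n\geq1$.
\end{pro}

\begin{proof}
We prove by induction that $X_n$ is irreducible and that the map $X_{n+1}\to X_n$ which forgets the last reflection has monodromy group $\mathfrak S_{d-1}$. For $n=1$ this holds because the monodromy group of $\pi$ is $\mathfrak S_d$, by the uniform position lemma \cite[\S III.1]{ACGH}. Assume that it holds for $n$ and fails for $n+1$.

\smallskip
{\bf Step 1.}-- \emph{We have $\ell_0^{-1}(\Delta)=\ell_n^{-1}(\Delta)$ in $X_n$.}

Put $K=\C(X_n)$. Adding one reflection at the beginning, or at the end, defines two extensions $K_-$ and $K_+$ of $K$, of degree $d-1$. By the induction hypothesis and time reversal, their Galois closures $M_-$ and $M_+$ both have group $\mathfrak S_{d-1}$. In particular $X_{n+1}$ is irreducible, with function field $K_-$. The monodromy group of $X_{n+2}\to X_{n+1}$ is $\Gal(M_+/M_+\cap K_-)$, so our assumption means that $M_+\cap K_-\neq K$. There is no field strictly between $K$ and $K_-$, because $\mathfrak S_{d-2}$ is maximal in $\mathfrak S_{d-1}$. Hence $K_-\subset M_+$, and therefore $M_-=M_+$.

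The extension $K_+$ corresponds to the pull-back of $\pi$ by the \'etale map $\ell_n$, from which the component given by $x_n$ has been removed. So the branch locus of $M_+$ in $X_n$ is $\ell_n^{-1}(\Delta)$. In the same way, that of $M_-$ is $\ell_0^{-1}(\Delta)$.

\smallskip
{\bf Step 2.}-- \emph{The curve $\Delta$ is contained in a curve which is invariant under all reflections.}

Say that two irreducible curves in $\Pd$ are adjacent if they are of the form $\pi(B)$ and $\pi(\sigma(B))$ for a horizontal curve $B\subset Y$. This relation is symmetric, and each curve has finitely many neighbors. Suppose that a curve $\Gamma_n$ lies at distance exactly $n$ from the set of components of $\Delta$, and let $\Gamma_0,\dots,\Gamma_n$ be a shortest path, with $\Gamma_0\subset\Delta$. These curves are pairwise distinct, so none of the horizontal curves joining them is the tangent section. A general line $\ell_0\in\Gamma_0$ can thus be reflected successively, at transversal intersection points $x_i\in C^\circ$, to general lines $\ell_i\in\Gamma_i$. We have $x_i\neq x_{i+1}$, since $\ell_{i-1}\neq\ell_{i+1}$. This is a point of $X_n$, and Step~1 gives $\Gamma_n\subset\Delta$, which is absurd.

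So only finitely many curves are connected to the components of $\Delta$. Let $\Gamma$ be their union. The horizontal components of $\pi^*\Gamma$ are permuted by $\sigma$. They have multiplicity $1$, except for the tangent section, which is fixed. The horizontal part of the divisor $\pi^*\Gamma$ is therefore $\sigma$-invariant.

\smallskip
{\bf Step 3.}-- \emph{Conclusion.}

We pass from this curve to an integral as in \cite{Glutsyuk:caustics}. Let $G(a,b,c)$ be a reduced equation of $\Gamma$, and set $R=G^2/(ab)^{\deg G}$. This rational function is not constant, because $\Gamma$ contains the dual curve of $C$. On $Y$, the function $\sigma^*R/R$ has no horizontal zero or pole, so it belongs to $\C(C)$ and is fixed by $\sigma^*$. Since $\sigma^*$ also inverts it, it equals $\pm1$. Hence the class of the fibers of $R$, once normalized, is an invariant class. This is a contradiction.
\end{proof}

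\subsection{The averaging operator}
Set $\delta_0=1$ and
\[
\delta_n=\frac{\ell_0^*L\cdot\ell_n^*L}{d(d-1)^{n-1}},
\]
where $\ell_0^*L$ and $\ell_n^*L$ are viewed as Cartier classes on $X_n$. For $0\leq i<j\leq n$, the map $X_n\to X_{j-i}$ that keeps the part of a trajectory between $\ell_i$ and $\ell_j$ is dominant. Hence, on $X_n$,
\begin{equation}\label{eq:gram}
\ell_i^*L\cdot\ell_j^*L=d(d-1)^{n-1}\,\delta_{|i-j|}\qquad(0\leq i,j\leq n).
\end{equation}
By the Hodge index theorem, $\delta_n\geq1$, and the normalized classes $\ell_i^*L$ are points of a hyperbolic space. The triangle inequality shows that the sequence $\operatorname{arccosh}\delta_n$ is subadditive.

\begin{pro}\label{pro:growth}
There is an integer $k\geq1$ such that $\delta_{2k}\geq6\delta_k$.
\end{pro}

\begin{proof}
Otherwise $\delta_{2^j}\leq6^j\delta_1$ for all $j$, and subadditivity gives $\frac1n\log\delta_n\to0$. Consider the operator
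\[
P=\tfrac1d\,\pi_*\sigma^*\pi^*
\]
on the Weil classes of $\Pd$. By (W3) it is continuous, and it preserves nef classes and Cartier classes.

\smallskip
{\bf Step 1.}-- \emph{The number $P^nL\cdot L$ is a convex combination of $\delta_0,\dots,\delta_n$.}

Fix an algebraic closure $\mathbf K$ of $\C(\Pd)$. A line $\ell\in\Pd(\mathbf K)$ which is generic over $\C$ is a dominant rational map from some surface to $\Pd$. It meets $C$ transversally in $d$ points, and the $d$ reflected lines $\ell'$ are again generic. For every Cartier class $\theta$,
\[
\ell^*(P\theta)=\frac1d\sum_{\ell'}\ell'^*\theta .
\]
Indeed, on a Galois closure of $\pi$ the sum is Galois invariant, so it comes from $\Pd$, and the projection formula identifies it with the pull-back of $\pi_*\sigma^*\pi^*\theta$.

Iterating, we see that $\ell^*(P^nL)$ is the average of $\ell''^*L$ over the endpoints $\ell''$ of the $d^n$ sequences of $n$ reflections starting at $\ell$. Two consecutive reflections at the same point cancel. After all such cancellations, a sequence is either empty or a generic point of some $X_m$ with $m\leq n$. By Proposition~\ref{pro:irreducible}, the product $\ell^*L\cdot\ell''^*L$, divided by the degree of $\ell$, is then equal to $\delta_0$ or $\delta_m$.

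\smallskip
{\bf Step 2.}-- \emph{Construction of an invariant class.}

Put $\theta_n=\sum_{i<n}P^iL$ and $s_n=\theta_n\cdot L$. By Step~1, $s_n\geq n$ and $s_n$ grows subexponentially. So $(P^nL\cdot L)/s_n=s_{n+1}/s_n-1$ tends to $0$ along a subsequence. By (W2), the class
\[
P(\theta_n/s_n)-\theta_n/s_n=(P^nL-L)/s_n
\]
tends to $0$ along this subsequence, and $\theta_n/s_n$ has a cluster value $\alpha$ along it. This class is nef, $\alpha\cdot L=1$, and $P\alpha=\alpha$. The class $\theta=\pi^*\alpha$ satisfies
\[
\theta\cdot\sigma^*\theta=d\,(\alpha\cdot P\alpha)=d\,\alpha^2=\theta^2=(\sigma^*\theta)^2 .
\]
By (W1), $\sigma^*\theta$ is a positive multiple of $\theta$. As $\sigma$ is an involution, $\sigma^*\theta=\theta$. So $\alpha$ is an invariant class, a contradiction.
\end{proof}

\subsection{The exceptional curve}
Let $Z_0\subset\Pd$ be the union of the dual curve of $C$ and of the pencils centered at the points of $C\setminus C^\circ$. A line outside $Z_0$ meets $C$ transversally, at $d$ points of $C^\circ$. If $B$ is a compact Riemann surface and $\ell\colon B\to\Pd$ is holomorphic, we write $\deg\ell$ for the degree of $\ell^*L$.

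\begin{thm}\label{thm:inequality}
There are an integer $k\geq1$ and an algebraic curve $Z\subset\Pd$ containing $Z_0$ with the following property. For every compact Riemann surface $B$, and every rational map $B\dashrightarrow X_{2k}$ such that no $\ell_i(B)$ is contained in $Z$,
\begin{equation}\label{eq:inequality}
\deg\ell_0+\deg\ell_{2k}\geq3\deg\ell_k .
\end{equation}
Moreover, $Z$ can be chosen with degree bounded in terms of $d$.
\end{thm}

\begin{proof}
{\bf Step 1.}-- \emph{Existence.} Take $k$ as in Proposition~\ref{pro:growth}. Let $\overline X$ be a smooth projective compactification of the irreducible surface $X_{2k}$ on which all the $\ell_i$ are morphisms. The classes $A_1=\ell_0^*L+\ell_{2k}^*L$ and $A_2=3\ell_k^*L$ are nef. By \eqref{eq:gram},
\[
A_1^2-2A_1\cdot A_2=d(d-1)^{2k-1}\,(2+2\delta_{2k}-12\delta_k)>0 .
\]
By Siu's inequality \cite[Thm.~2.2.15]{Lazarsfeld}, this implies that $A_1-A_2$ is big. So a positive multiple of $A_1-A_2$ is linearly equivalent to an effective divisor $\Theta$. Let $Z$ be a curve containing $Z_0\cup\ell_0(\Theta)$. A map as in the statement extends to a morphism $B\to\overline X$ whose image is not contained in $\Theta$. The pull-back of $\Theta$ has non-negative degree, and this is \eqref{eq:inequality}.

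\smallskip
{\bf Step 2.}-- \emph{Uniformity.} Let $W$ be an irreducible subvariety of the space of plane curves of degree $d$, in which admissible curves are Zariski dense. By Noetherian induction, it suffices to bound $\deg Z$ on a dense Zariski open subset of $W$.

Let $C_W$ be the geometric generic member of $W$. It is reduced and irreducible, because this is an open condition. It is not a spiral, for Equation~\eqref{eq:spiral} would then specialize to all curves in a dense open subset of $W$. The field $\overline{\C(W)}$ is isomorphic to $\C$, and the constructions of Step~1 are algebraic. So we obtain $k$, $\overline X$, $\Theta$ and $Z$ for $C_W$.

These data, together with the maps $\ell_i$ and the linear equivalence, are defined over a finite extension of $\C(W)$. They spread out over a variety $W'$ that dominates $W$. After shrinking $W'$, the following holds for each $s\in W'$. The curve $Z_s$ contains the curve $Z_0$ of $C_s$. The projective surface $\overline X_s$ contains the variety of trajectories of $C_s$ of length $2k$ with no side in $Z_s$. The divisor $\Theta_s$ is effective, it is equivalent to a positive multiple of $A_1-A_2$, and $\ell_0(\Theta_s)\subset Z_s$. Hence \eqref{eq:inequality} holds for $C_s$ and $Z_s$, and the degree of $Z_s$ does not depend on $s$.
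\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:complex}]
Take $k$ and $Z$ as in Theorem~\ref{thm:inequality}. The $n$-periodic trajectories with no side in $Z$ form a quasi-projective variety. If it is infinite, it contains an irreducible curve. Let $B$ be the smooth projective model of this curve, and let $d_i$, for $i\in\Z/n\Z$, be the degree of $\ell_i\colon B\to\Pd$. The sides determine the vertices up to finitely many choices, so $\sum_id_i>0$. On the other hand $d_i+d_{i+2k}\geq3d_{i+k}$ for all $i$. Summing over $i$ gives $\sum_id_i\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:height}]
In Step~1 above, we can choose $\overline X$, $\Theta$ and $Z$ over $\overline\Q$. The $n$-periodic trajectories with no side in $Z$ form a finite variety defined over $\overline\Q$, so they are algebraic. Let $h$ be the logarithmic Weil height on $\Pd$. A height associated with $\Theta$ is bounded below outside $\Theta$. Hence there is a constant $c$ such that
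\[
h(\ell_i)+h(\ell_{i+2k})\geq3h(\ell_{i+k})-c
\]
along each of these trajectories. Choosing $i$ such that $h(\ell_{i+k})$ is maximal, we get $h(\ell_{i+k})\leq c$.
\end{proof}

\section{From complex curves to convex tables}\label{sec:real}

\subsection{Edges}
Let $\Omega$ be an algebraic table of degree $d\geq3$. A line of $\A$ crosses $\partial\Omega$ transversally, so $T$ is a real analytic diffeomorphism of $\A$; its graph is semi-algebraic. By Lemma~\ref{lem:table}, Theorem~\ref{thm:inequality} provides an integer $k$ and a curve $Z$. A piece of $T$-orbit with no line in $Z$ is a trajectory in the sense of \S\ref{par:reflection}.

The real oriented lines whose underlying line belongs to $Z$ form a real algebraic set $\widetilde Z$, of dimension $1$ and of degree bounded in terms of $d$. Remove its finitely many singular points. What remains is a real analytic curve, whose number of connected components is bounded by an integer $N(d)$ (see \cite{BCR} for the facts on semi-algebraic sets used in this section). The boundary of $\A$ consists of the two circles of oriented tangents to $\partial\Omega$, which lie in $\widetilde Z$. So a component that meets $\A$ is contained in $\A$. We call such a component an {\bf edge}. There are at most $N(d)$ edges, and they cover $\widetilde Z\cap\A$ up to a finite set.

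\subsection{Proof of Theorem~\ref{mthm:main}}
Let $\Per_q\subset\A$ be the set of points of minimal period $q$, and assume that it is infinite. By Theorem~\ref{mthm:complex}, all but finitely many orbits in $\Per_q$ meet $\widetilde Z$. So the semi-algebraic set $\Per_q\cap\widetilde Z$ is infinite, and it contains an arc of some edge $J$. By analytic continuation, $T^q$ is the identity on $J$. If the same edge arises for $q$ and $q'$, then each of these integers divides the other. This proves Assertion~(2).

Now let $\Gamma$ be a rational caustic, with rotation number $p/q$ in lowest terms. It is an invariant subset of $\Per_q$, so uncountably many of its points lie on one edge $J$. Again $T^q$ is the identity on $J$, and by continuity all points of $J$ have rotation number $p/q$. Hence rational caustics have at most $N(d)$ distinct rotation numbers.

It remains to recall why two rational caustics $\Gamma_1$, $\Gamma_2$ with the same rotation number coincide. By Birkhoff's theorem they are graphs over $\partial\Omega$. Their minimum and their maximum are also rational caustics with that rotation number, so we may assume $\Gamma_1\leq\Gamma_2$. Let $f_1$ and $f_2$ be the lifts of the induced circle homeomorphisms. The twist property gives $f_1\leq f_2$, with strict inequality wherever the graphs differ. Since $f_1^q=f_2^q=\mathrm{id}+p$, the graphs are equal. \qed

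\begin{proof}[Proof of Corollary~\ref{cor:birkhoff}]
Let $F$ be an iterate of $T$ that preserves each leaf and its orientation. It lifts to a continuous family $(f_s)$ of homeomorphisms of $\R$, indexed by an interval, with continuous rotation number $\rho(s)$. Let $p/q$ be a reduced fraction lying strictly between two values of $\rho$. We claim that $f_s^q=\mathrm{id}+p$ for some $s$.

If $\rho=p/q$ on an open interval, every recurrent point in the corresponding annulus is fixed by $F^q$. Such points are dense by Poincar\'e's recurrence theorem, and the claim holds on the whole interval. Otherwise the closures of $\{\rho<p/q\}$ and $\{\rho>p/q\}$ cover the parameter interval, so they share a point $s$. As $f_{s'}^q-\mathrm{id}-p$ is negative for $s'$ in the first set and positive for $s'$ in the second, the claim holds at $s$.

Thus $F$ has infinitely many points of minimal period $q$, for infinitely many $q$. The same is then true of $T$, and $d=2$ by Theorem~\ref{mthm:main}.

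Under Property~(b), the leaves are disjoint graphs and, taking $F=T$, the family $(f_s)$ is strictly monotone. Then $\rho$ cannot be an irrational constant (see \cite[\S11.1]{KH}). It cannot be a rational constant either, since we would get $f_s^q=\mathrm{id}+p$ for all $s$. So the first assertion applies.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:algebraic}}
The complexification of $T$ may act on an invariant curve by a correspondence with two different degrees. The assumption on the action is used to exclude this, through the following lemma.

\begin{lem}\label{lem:balanced}
Let $\varphi,\varphi'\colon B\to B'$ be non-constant holomorphic maps between compact Riemann surfaces. Let $\lambda$ be a meromorphic $1$-form on $B'$ which is not exact. If $\varphi'^*\lambda-\varphi^*\lambda$ is exact, then $\deg\varphi=\deg\varphi'$.
\end{lem}

\begin{proof}
Pulling back by a map multiplies the sum of the absolute values of the residues by the degree of the map. This settles the case where $\lambda$ has a non-zero residue. Otherwise $\lambda$ defines a non-zero class in $H^1(B';\C)$. Pulling back multiplies the square of the $L^2$-norm of its harmonic representative by the degree, and we conclude in the same way.
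\end{proof}

If a line with unit vector $e$ is reflected at $x\in\partial\Omega$ to a line with unit vector $e'$, then $e'-e$ is normal to $\partial\Omega$. Hence
\begin{equation}\label{eq:exact}
T^*\lambda-\lambda=\langle x,d(e'-e)\rangle=d\langle x,e'-e\rangle ,
\end{equation}
and the function $\langle x,e'-e\rangle$ is analytic and semi-algebraic on $\A$.

Let $\Gamma$ be a curve as in Theorem~\ref{mthm:algebraic}, with $T^q(\Gamma)=\Gamma$. Suppose that no $T^j(\Gamma)$ is contained in $\widetilde Z$. For $0\leq j\leq q+2k$, consider the coordinates of the line $T^j(\gamma)$ and of its endpoints, as functions of $\gamma\in\Gamma$. They are analytic and semi-algebraic, so they generate over $\C$ the function field of a compact Riemann surface $B$. Let $d_j>0$ be the degree of the map $\ell_j\colon B\to\Pd$ given by the $j$-th line. By Theorem~\ref{thm:inequality},
\begin{equation}\label{eq:window}
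d_j+d_{j+2k}\geq3d_{j+k}\qquad(0\leq j<q).
\end{equation}

For $0\leq j\leq2k$, let $B_j$ be the smooth projective model of the Zariski closure of $T^j(\Gamma)$ in the complexified space of oriented lines. The maps $T^j$ and $T^{j+q}$ induce two maps $\varphi,\varphi'\colon B\to B_j$. By \eqref{eq:exact}, the form $\varphi'^*\lambda-\varphi^*\lambda$ is exact, and $T^j(\Gamma)$ has the same action as $\Gamma$. This action is non-zero, so $\lambda$ is not exact on $B_j$. Lemma~\ref{lem:balanced} gives $\deg\varphi=\deg\varphi'$, that is, $d_{j+q}=d_j$. Summing \eqref{eq:window} over $j$ now gives $\sum_{j<q}d_j\leq0$, which is absurd.

So some $T^j(\Gamma)$ lies in $\widetilde Z$, and it contains an edge. Two distinct regular analytic simple closed curves cannot share an arc. There are therefore at most $N(d)$ orbits of such curves. Finally, if a caustic is an analytic algebraic oval of positive curvature, its positively oriented tangents form an invariant curve of this kind. \qed

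\subsection{Open problems}
The bound $N(d)$ comes from a Noetherian induction, and we do not compute it. Nor do we bound the exceptional periods in Theorem~\ref{mthm:main}.

\begin{que}
Can $N(d)$ be chosen independently of $d$?
\end{que}

An invariant circle with rational rotation number need not be a rational caustic: it may consist of connections between isolated periodic points. We do not know that such connections are algebraic, so Theorem~\ref{thm:inequality} does not apply to them.

\begin{que}
Let $\Omega$ be an algebraic table which is not an ellipse. Are there only finitely many rational numbers among the rotation numbers of its non-contractible invariant circles?
\end{que}

By a theorem of Angenent \cite{Angenent}, a positive answer would imply that all these tables have positive topological entropy.

Lastly, Proposition~\ref{pro:irreducible} uses the irreducibility of $C$, and the bounds \eqref{eq:mass} use the fact that the isotropic lines form two separate pencils. Our results therefore do not cover piecewise algebraic tables, or billiards on the sphere and in the hyperbolic plane.

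\end{document}
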